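\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\tA}{\tilde A}
\newcommand{\tB}{\tilde B}
\newcommand{\tw}{\tilde\omega}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}

\title{The critical equation of state of the 2D Ising model\\
beyond the scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the field-dependent part of the free energy of the square-lattice
Ising model is a homogeneous function of two explicit nonlinear scaling fields, up
to an error $O(r^{15/4}|\log r|)$, where $r\sim|t|+|h|^{8/15}$. The estimate is
uniform in the whole critical region of the $(t,h)$ plane, and the exponent is
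that of the analytic background. It follows that the equation of state, including
its first correction to scaling, holds with relative error $O(r^{7/4-\eta})$ for
any $\eta>0$, up to the coexistence curve. The proof uses an explicit blocking
transformation of the transfer matrix.
\end{abstract}

\section{Introduction}

The two-dimensional Ising model is solved in zero field \cite{OY}, but what is
known about it in the rest of the $(t,h)$ plane depends largely on the scaling
hypothesis \cite{WG} and on its refinement by nonlinear scaling fields \cite{AF}.
Caselle, Hasenbusch, Pelissetto and Vicari \cite{CHPV} assumed this structure in
order to extrapolate transfer-matrix data to the critical point. They obtained the
couplings $r_{2n}$ and, from them, an approximate equation of state in the whole
critical region. The scaling function has since been computed much more precisely,
by truncating the free-fermion space \cite{FZ}, with corner transfer matrices
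\cite{MBBD}, and with improved parametric forms \cite{KS}. These works also take
the scaling form as an input, although Ref.~\cite{MBBD} tests it numerically to
high accuracy.

The rigorous results are less complete. In zero field the scaling limit of the
correlation functions is known \cite{WMTB,PT}, and so is the first correction to
the susceptibility \cite{WMTB}. On the critical isotherm Camia, Garban and Newman
proved $M\asymp h^{1/15}$ \cite{CGN14} and constructed the continuum field
\cite{CGN16}, and Camia, Jiang and Newman showed that $M/h^{1/15}$ converges
\cite{CJN}. Scaling relations up to constants are proved in Ref.~\cite{DM}. For
$t>0$, convergence of the rescaled free energy and of its first two field
derivatives is contained in recent work on coupled planes; see Ref.~\cite{QJL} and
the papers quoted there. To our knowledge no rate of convergence, and no
correction to scaling, has been established for the equation of state in the whole
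$(t,h)$ plane.

In this paper we obtain both. We prove the scaling form used in
Ref.~\cite{CHPV}, with the coefficients $c_t=c_h=\beta_c/\sqrt2$ of its scaling
fields, up to the order at which the analytic background appears. The error is
uniform in both phases, on the critical isotherm and on the coexistence curve. We
do not give new numerical values for the scaling function. What we determine is
how closely the lattice model follows it.

The idea is to replace the transfer matrix by a quantum chain and to compare this
chain with a coarser one through the variational principle. The blocking
transformation is of the wavelet type that has been used for free fermions
\cite{wav}. The new point is to control it in a magnetic field, where the model is
not free. For this we combine an occupation-number bound, in the spirit of
constructive field theory \cite{Rosen}, with linear relations for the spin operator
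of the Wiener--Hopf type familiar in zero field \cite{SMJ}.

Sec.~\ref{s2} fixes the notation and states the results. The renormalization step
is constructed in Sec.~\ref{s3} and iterated in Sec.~\ref{s4}, where we derive the
equation of state. Sec.~\ref{s5} contains some final remarks. An operator
expansion needed in Sec.~\ref{s3} is proved in App.~\ref{aA}, and bounds on the
field derivatives of the free energy in App.~\ref{aB}.

\section{Scaling form of the free energy in the critical region}
\label{s2}

We consider spins $\sigma_x=\pm1$ on $\mathbb Z^2$ with weight
$\exp(\beta\sum_{\langle x,y\rangle}\sigma_x\sigma_y+h\sum_x\sigma_x)$, and we
take $h\ge0$. Let $t=(\beta_c-\beta)/\beta_c$, and let $F(t,h)$ be the logarithm
of the partition function per site in infinite volume. We write $M=\partial_hF$
and $\chi_n(t)=\partial_h^nF(t,0)$. Derivatives at $h=0$ are taken from the right.

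The dual coupling is defined by $\sinh2\beta\sinh2\beta^*=1$. We set
$m=2(\beta^*-\beta)$ and $c=\beta_c/\sqrt2$, and we introduce the scaling fields
\begin{equation}
u_t=\frac{m}{4\beta_c}=t+ct^2+O(t^3),\qquad u_h=h\,(1+cu_t).
\label{fields}
\end{equation}
The distance from the critical point and the basic error are
\begin{equation}
r=|u_t|+u_h^{8/15},\qquad \Delta=r^{15/4}|\log r| .
\end{equation}
All estimates refer to sufficiently small $r>0$. The constants in $O(\cdot)$,
$\lesssim$ and $\asymp$ do not depend on $t$ and $h$.

\begin{theorem}\label{t1}
There is a continuous function $G$ on $\mathbb R\times[0,\infty)$, satisfying
$G(\lambda u,\lambda^{15/8}v)=\lambda^2G(u,v)$ for all $\lambda>0$, such that
\begin{equation}
F(t,h)-F(t,0)=G(u_t,u_h)+O(r^{15/4}|\log r|).
\label{main}
\end{equation}
\end{theorem}

\begin{theorem}\label{t2}
Away from the origin $G$ is infinitely differentiable in $v$. For every $n\ge1$
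and $\eta>0$,
\begin{equation}
\partial_h^nF(t,h)=(1+cu_t)^n\,\partial_v^nG(u_t,u_h)+O(r^{15/4-15n/8-\eta}).
\label{der}
\end{equation}
\end{theorem}

For $t>0$ the equation of state is conveniently written in the variables of
Ref.~\cite{CHPV},
\begin{equation}
z=\Big(\frac{-\chi_4}{\chi_2^3}\Big)^{1/2}M,\qquad
\Big(\frac{-\chi_4}{\chi_2}\Big)^{1/2}h={\cal B}_t(z)
=z+\frac{z^3}6+\sum_{n\ge3}\frac{r_{2n}(t)\,z^{2n-1}}{(2n-1)!}.
\label{Bt}
\end{equation}

\begin{cor}
Let $\cM=\partial_vG$ and $\eta>0$.
\begin{enumerate}
\item[(a)] In the whole critical region,
\begin{equation}
M=(1+cu_t)\,\cM(u_t,u_h)\,\big[1+O(r^{7/4-\eta})\big].
\label{eos}
\end{equation}
\item[(b)] Let $C_n^\pm=\partial_v^nG(\pm1,0)$. For every $n\ge1$, as $t\to0^\pm$,
\begin{equation}
|t|^{15n/8-2}\chi_n(t)=C_n^\pm\Big(1-\frac{7n-16}{8\sqrt2}\,\beta_ct\Big)
+O(|t|^{7/4-\eta}).
\label{amp}
\end{equation}
\item[(c)] There is a smooth function ${\cal B}$ on $[0,\infty)$ such that
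${\cal B}_t={\cal B}+O(t^{7/4-\eta})$ on bounded intervals, together with each
derivative. In particular $r_{2n}(t)=r_{2n}+O(t^{7/4-\eta})$.
\end{enumerate}
\end{cor}

The coefficient in Eq.~(\ref{amp}) is the coefficient $\alpha_1$ used in the fits
of Ref.~\cite{CHPV}. For $n=1,2$ it agrees with the known expansions of the
spontaneous magnetization and of the susceptibility \cite{OY,WMTB}.

The exponent $15/4$ is that of a term $h^2$. The susceptibility is known to contain
a constant term $D_0=-0.104133\ldots$ \cite{KAP}. If Eq.~(\ref{main}) held with a
larger exponent, the proof of Theorem~\ref{t2} would give $D_0=0$. The exponent
therefore cannot be increased.

\section{Renormalization with transfer-matrix techniques}
\label{s3}

\subsection{The transfer matrix as a quantum chain}

Let $X_x,Z_x$, $x\in\mathbb Z$, be Pauli matrices. We introduce anticommuting
Hermitian operators $A_x,B_x$, with square one, such that
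\begin{equation}
X_x=-iA_xB_x,\qquad Z_xZ_{x+1}=iA_{x+1}B_x .
\end{equation}
As in Ref.~\cite{Araki}, we adjoin $Z\equiv Z_0$ to the algebra of these Majorana
operators. It anticommutes with $A_x$ for $x\ge1$ and with $B_x$ for $x\ge0$, and
it commutes with the others. The spin algebra is the part that is even in the
Majorana operators, and its states are extended by zero to the odd part. Complex
conjugation fixes $Z$ and $A_x$ and reverses $B_x$. A state invariant under it is
called real.

For $f=\sum_xf_x\zeta^x$, $\zeta=e^{ik}$, we write $A(f)=\sum_xf_xA_x$, and
similarly $B(f)$. A function $b$ with real coefficients defines the chain
\begin{equation}
H=H_0-h\sum_xZ_x,\qquad H_0=\frac i2\sum_xA(\zeta^xb)B_x .
\end{equation}
With $\varepsilon=|b|$ and $U=b/|b|$ we have
\begin{equation}
[H_0,B(f)]=iA(bf),\qquad a(f)\equiv\tfrac12[B(f)-iA(Uf)],\qquad
[H_0,a(f)]=-a(\varepsilon f).
\label{comm}
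\end{equation}
We need two choices of $b$. The first,
\begin{equation}
b_Q=e^{m/2}-e^{-m/2}\zeta ,
\end{equation}
gives the quantum Ising chain,
$H_0=-\frac12\sum_x(e^{m/2}X_x+e^{-m/2}Z_xZ_{x+1})$. The second, $b_R$, gives the
logarithm of the row-to-row transfer matrix in zero field,
\begin{equation}
e^{-H_0}=e^{\frac\beta2\sum Z_xZ_{x+1}}\,e^{\beta^*\sum X_x}\,
e^{\frac\beta2\sum Z_xZ_{x+1}} .
\label{T0}
\end{equation}
On each Fourier mode, $[H_0,\cdot\,]$ is the $2\times2$ matrix with off-diagonal
entries $ib$ and $-i\bar b$. The three factors in Eq.~(\ref{T0}) correspond to
$b=-\beta\zeta$, $2\beta^*$ and $-\beta\zeta$. Multiplying the three matrix
exponentials we find
\begin{align}
\cosh\varepsilon_R&=\cosh m+1-\cos k,\\
\frac{\sinh\varepsilon_R}{\varepsilon_R}\,b_R&=
\sinh2\beta^*\cosh^2\!\beta\,(1-e^{-2\beta-2\beta^*}\zeta)(1-e^{-m}\zeta).
\end{align}
Thus $b_R=\rho\,b_Q$, where $\rho$ is analytic in $(m,\zeta)$ near $m=0$,
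$|\zeta|=1$. It has no zeros there, its winding number vanishes, and $\rho(1)>0$.
For both chains, and $|k|\le\pi$,
\begin{equation}
\varepsilon\asymp|m|+|k|,\qquad
\varepsilon=\sqrt{m^2+k^2}+O\big((m^2+k^2)^{3/2}\big),\qquad
|\partial_k^jU|\lesssim|k|^{-j}.
\label{disp}
\end{equation}

Let $e(m,h)$ be the ground-state energy per site and $W(m,h)=e(m,0)-e(m,h)$. For a
periodic state $\omega$, let $\bar Z$ be the mean of $\omega(Z_x)$ over a period.
Define the operator $0\le\cN\le1$ by
$\omega(a(f)^\dagger a(f))=\langle f,\cN f\rangle$. If $f$ has real coefficients,
then $a(f)^\dagger a(f)=\frac12\|f\|^2+\frac i2A(Uf)B(f)$. Taking
$f=\zeta^x\sqrt\varepsilon$ and averaging over $x$, we see that the mean value of
$H_0$ per site is $e(m,0)+\tr(\varepsilon\cN)$, where $\tr$ is the trace per site.
Hence
\begin{equation}
W(m,h)=\max_\omega\,\big[h\bar Z-\tr(\varepsilon\cN)\big],
\label{var}
\end{equation}
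where $\omega$ runs over the states of any given period.

The maximum is attained at a limit point of translation averages of real ground
states of open chains. We call such a limit point a ground state. It is real and
translation invariant, and it satisfies
\begin{equation}
\omega(C^\dagger[H,C])\ge0 .
\label{stab}
\end{equation}
This holds for local $C$ and, by continuity, for any Majorana bilinear $C$ with
rapidly decreasing coefficients.

\begin{lemma}\label{l1}
$F(t,h)-F(t,0)=W_R(m,h)+O(h^2)$.
\end{lemma}

\begin{proof}
Define $H_L$ by Eq.~(\ref{T0}) on an open chain of $L$ sites. The operator
$e^{-H_L}$ acts on the Majorana operators by a positive banded matrix, whose
spectrum lies in a fixed compact subset of $(0,\infty)$. The logarithm is
approximated there by polynomials at a geometric rate. Therefore $H_L$ is quadratic,
its couplings decay exponentially, uniformly in $L$ and $m$, and it differs from the
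restriction of $H_0$ by a bounded boundary term.

Let $V=h\sum Z_x$, and let $E_L$ be the lowest eigenvalue of $H_L-V$. Let
$\lambda(s)$ be the largest eigenvalue of $e^{sV/2}e^{-sH_L}e^{sV/2}$, with unit
eigenvector $\Omega$. The transfer matrix in a field has largest eigenvalue
$(2\sinh2\beta)^{L/2}\lambda(1)$. Segal's inequality
$\|e^{P+Q}\|\le\|e^{P/2}e^Qe^{P/2}\|$ for Hermitian $P,Q$ \cite{RS} gives
$\log\lambda(1)\ge-E_L$.

For the opposite bound we use
$e^{-sH_L}e^{sV/2}\Omega=\lambda e^{-sV/2}\Omega$. For almost every $s$,
\[
\frac{d\log\lambda}{ds}
=\langle\Omega,(V-e^{sV/2}H_Le^{-sV/2})\Omega\rangle
=\langle\Omega,\big(V-\cosh(\tfrac s2\,{\rm ad}V)H_L\big)\Omega\rangle ,
\]
where the second equality follows by taking the real part. For $s\le1$, the
hyperbolic cosine changes a term acting on $\ell$ sites by at most
$\cosh(h\ell)-1$ times its norm. The derivative is thus at most $-E_L+O(h^2L)$.
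Integrating from $\lambda(0)=1$, we obtain $\log\lambda(1)=-E_L+O(h^2L)$. It
remains to divide by $L$ and let $L\to\infty$.
\end{proof}

\subsection{Occupation numbers in a field}

In a translation-invariant state $\cN$ is multiplication by a function
$0\le\nu(k)\le1$. We show that the field excites few fermions of large momentum.

\begin{lemma}\label{l2}
In a ground state of either chain,
$\int(m^2+k^2)^{3/2}\nu(k)\,dk\lesssim\Delta$.
\end{lemma}

\begin{proof}
A single fermion creates a string of reversed spins, whose energy is extensive. We
therefore remove a fast fermion and end its string on a slow one.

Fix a momentum scale $K$. We choose two bump functions $f,g$ with real coefficients
and norm one, both smooth on the scale $K$. The first vanishes for $|k|\le K/2$ and
is of order $K^{-1/2}$ for $K\le|k|\le2K$. The second vanishes for
$|k|\ge\delta K$, where $\delta$ is a small constant. Put $C=B(g)a(f)$ and
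$n_f=\omega(a(f)^\dagger a(f))=\omega(C^\dagger C)$. Eqs.~(\ref{comm}) and
(\ref{stab}) and the Schwarz inequality give
\begin{equation}
\int\varepsilon|f|^2\nu\,\frac{dk}{2\pi}\le
\|bg\|\,n_f+h\sqrt{n_f}\,\sum_x\|[Z_x,C]\| .
\label{occ}
\end{equation}
The left side is at least a constant times $Kn_f$, while
$\|bg\|\lesssim\delta K+|m|$. If $\delta$ is small and $K/|m|$ is large, the first
term on the right can be absorbed into the left side.

Conjugation of $C$ by $Z_x$ reverses the Majorana operators on one side of $x$.
Since $C$ is even, we may choose the side away from the origin. By
Eq.~(\ref{disp}), the tails of $g$, $f$ and $Uf$ beyond $x$ have norm
$O((1+K|x|)^{-2})$. The sum in Eq.~(\ref{occ}) is therefore $O(1/K)$, and
$n_f\lesssim h^2/K^4$. It follows that
\[
\int_{K\le|k|\le2K}(m^2+k^2)^{3/2}\nu\,dk\lesssim h^2 .
\]
We sum this over the dyadic shells above $K_0$, a large multiple of
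$|m|+\sqrt h$, and we use $\nu\le1$ below $K_0$. The total is
$O(K_0^4+h^2|\log K_0|)=O(\Delta)$.
\end{proof}

\subsection{The blocking transformation}

Fix a block size $p\in\{1,2,3\}$. The sites of $p\mathbb Z$ will carry a quantum
Ising chain of mass $pm$, and the other sites will be frozen at $X=1$. We write
$\tA_y=A_{py}$ and $\tB_y=B_{py}$. Let $\tilde U$ be the phase of $b_Q$ at mass
$pm$, and define
\begin{align}
\tilde a_0(f)&=\tfrac12[\tB(f)-i\tA(\tilde Uf)],\\
\tilde a_l(f)&=\tfrac12\sum_yf_y(B_{py+l}-iA_{py+l}),\qquad 1\le l<p .
\end{align}
We denote the momentum conjugate to $y$ by $K$. A $p$-periodic state $\tw$ has a
$p\times p$ occupation matrix $N(K)\ge0$, defined by
$\tw(\tilde a_l(f)^\dagger\tilde a_{l'}(g))=\int\bar fN_{ll'}g\,dK/2\pi$. We set
\begin{equation}
\cD=\int_{-\pi}^\pi\Big[(m^2+K^2)^{3/2}N_{00}+\sum_{l\ge1}N_{ll}\Big]
\frac{dK}{2\pi},\qquad
\cE=\cD^{1/2}+m^2\big|\log|m|\big|^{1/2}.
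\end{equation}
Note that
\begin{equation}
Z_0Z_p=i\tA_1\tB_0\prod_{0<x<p}X_x,\qquad
0\le\tw(1-X_x)\le2\cD\quad(x\notin p\mathbb Z).
\label{ZZ}
\end{equation}

For a linear combination $\Gamma=\sum_S\Gamma_S\psi_S$ of ordered products
$\psi_S$ of distinct Majorana operators, let
\[
\|\Gamma\|_a=\sum_S|\Gamma_S|\prod_{\psi\in S}(2+|x_\psi|)^a ,
\]
where $x_\psi$ is the site of $\psi$. These norms are submultiplicative. We call
$\Gamma$ \emph{localized} if it is even and all of them are finite. The next lemma,
proved in App.~\ref{aA}, states that $Z\Gamma$ acts as a multiple of the spin
whenever $\cD$ is small.

\begin{lemma}\label{l3}
There are $a>0$ and linear functionals $\ell_0,\ell_1$, independent of $m$ and
bounded in $\|\cdot\|_a$, such that for every localized $\Gamma$ and every real
$p$-periodic state,
\[
\tw(Z\Gamma)=[\ell_0(\Gamma)+m\,\ell_1(\Gamma)]\,\tw(Z)+O(\|\Gamma\|_a\,\cE).
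\]
\end{lemma}

We now define the filters. Let $\theta(K)$ be smooth, odd and $2\pi$-periodic, with
$\theta(K)=K$ for $|K|\le1$. Let $R\in SO(p)$ have first column
$p^{-1/2}(1,\dots,1)$. We set
\begin{equation}
\varphi_l=\sum_{j=0}^{p-1}\zeta^je^{-ij\theta(pk)/p}R_{jl},\qquad 0\le l<p .
\end{equation}
The matrix $e^{-ij\theta/p}R_{jl}$ is unitary, so the functions
$\zeta^{py}\varphi_l$ form an orthonormal basis. Their coefficients are real. For
$|k|\le1/p$ we have $\varphi_0=\sqrt p$ and $\varphi_l=0$ for $l\ge1$. Moreover,
$\varphi_0$ vanishes near the other $p$th roots of unity.

\begin{lemma}\label{l4}
There is an automorphism $\alpha$, commuting with complex conjugation and with the
shift by $p$ sites, such that
\begin{equation}
\alpha(\tilde a_l(f))=a_R\big(f(\zeta^p)\varphi_l\big),\qquad
\alpha^{-1}(Z_j)=Z\,\Gamma_j(m)\quad(0\le j<p).
\label{alpha}
\end{equation}
Each $\Gamma_j$ is localized, and it is a smooth function of $m$ near $m=0$ in
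every norm $\|\cdot\|_a$.
\end{lemma}

\begin{proof}
Put $\varphi'_0=U_R\,\varphi_0/\tilde U(\zeta^p)$ and $\varphi'_l=U_R\varphi_l$
for $l\ge1$. The functions $\zeta^{py}\varphi_l'$ are again a real orthonormal
basis. The orthogonal maps
\begin{equation}
B_{py+l}\mapsto B(\zeta^{py}\varphi_l),\qquad
A_{py+l}\mapsto A(\zeta^{py}\varphi'_l)
\label{maps}
\end{equation}
give the first relation in Eq.~(\ref{alpha}).

The $\varphi_l'$ are jointly smooth in $(m,k)$, also at $m=0$. Indeed, $U_R$ is
singular only at $\zeta=1$, and $\tilde U(\zeta^p)$ only at the $p$th roots of
unity. The vanishing of the $\varphi_l$ removes all these singularities except that
of $\varphi_0'$ at $\zeta=1$. Near that point $U_R/\tilde U(\zeta^p)$ is the phase
of $\rho/\sum_{j<p}e^{-jm}\zeta^j$, which is smooth.

Both maps (\ref{maps}) can be joined to the identity through $p$-periodic
orthogonal maps with rapidly decreasing matrix elements. For the first we deform
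$\theta$ to $0$ and $R$ to $1$. For the second we begin by moving $m$ linearly to a
fixed small $m_0>0$. There $U_R$ and $\tilde U$ are exponentials of $i$ times
smooth odd periodic functions, which we deform to zero. This reduces the second map
to the first. The path is piecewise smooth in its parameter $s$ and smooth in $m$.

The path is generated by $p$-periodic Hamiltonians that are sums of terms $iAA$ and
$iBB$ with real, rapidly decreasing couplings. The corresponding finite-volume
evolutions converge to automorphisms \cite{NSY}. Their endpoint is $\alpha$, and it
has the stated symmetries.

Let $\gamma_s$ be the path from the identity to $\alpha^{-1}$, with
$\dot\gamma_s=\gamma_s\circ i[{\cal K}_s,\cdot\,]$. We have
$i[{\cal K}_s,Z]=Zq_s$, where $q_s=i(Z{\cal K}_sZ-{\cal K}_s)$. Only terms that
straddle the origin contribute to $q_s$, so both $q_s$ and $\gamma_s(q_s)$ are
localized bilinears. Hence $\gamma_s(Z)=Z\Gamma(s)$, where
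$\dot\Gamma=\Gamma\,\gamma_s(q_s)$ and $\Gamma(0)=1$. This is a linear equation in
each of the Banach algebras defined by $\|\cdot\|_a$, with coefficients smooth in
$m$. The claim for $j=0$ follows. For the other $j$ we multiply by
$\alpha^{-1}(Z_0Z_j)$, which is a finite product of localized bilinears.
\end{proof}

\subsection{Comparison of the energies}

Let $M_R(m)$ and $M_Q(m)$ be the values of $\partial_hW$ at $h=0^+$.

\begin{prop}
There is a real affine function $\kappa_p(m)$ such that
\begin{align}
W_R(m,h)&=p^{-2}\,W_Q\big(pm,\,p^2\kappa_p(m)h\big)+O(\Delta),\label{cmp}\\
M_R(m)&=|\kappa_p(m)|\,M_Q(pm)+O\big(m^2\big|\log|m|\big|^{1/2}\big).\label{cmpM}
\end{align}
\end{prop}

\begin{proof}
Let $\omega$ be any real $p$-periodic state and let $\tw=\omega\circ\alpha$. Let
$\hat\omega$ be the restriction of $\tw$ to the spins on $p\mathbb Z$. We regard
$\hat\omega$ as a translation-invariant state of the quantum Ising chain of mass
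$pm$, and we denote the quantities of that chain by a hat. We compare the two terms
of Eq.~(\ref{var}) for $\omega$ and for $\hat\omega$.

By Lemmas~\ref{l3} and \ref{l4}, after expanding $\Gamma_j$ to first order in $m$
and taking real parts,
\begin{equation}
\bar Z(\omega)=\kappa_p(m)\,\hat\omega(Z)+O(\cE).
\label{Zcmp}
\end{equation}

In the basis $\zeta^{py}\varphi_l$, multiplication by $\varepsilon_R$ is a bounded
$p\times p$ matrix function of $K$, and $\cN$ is represented by $N(K)$. For
$|K|\le1$ the channel $l=0$ decouples in the former matrix. Its entry is
$\varepsilon_R(K/p)$, which equals $p^{-1}\hat\varepsilon(K)+O((m^2+K^2)^{3/2})$ by
Eq.~(\ref{disp}). The other channels, and the momenta $|K|>1$, contribute $O(\cD)$.
Therefore
\begin{equation}
\tr(\varepsilon_R\cN)=p^{-2}\int\hat\varepsilon N_{00}\frac{dK}{2\pi}+O(\cD)
=p^{-2}\tr(\hat\varepsilon\hat\cN)+O(\cD).
\label{Ecmp}
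\end{equation}
The last step replaces $i\tA_1\tB_0$ by $Z_0Z_p$ in the energy density. By
Eq.~(\ref{ZZ}) this costs $O(\cD)$, because $1-\prod X_x$ is positive and commutes
with $i\tA_1\tB_0$. With $\hat h=p^2\kappa_ph$ we obtain
\begin{equation}
h\bar Z(\omega)-\tr(\varepsilon_R\cN)
=p^{-2}\big[\hat h\,\hat\omega(Z)-\tr(\hat\varepsilon\hat\cN)\big]+O(\cD+h\cE).
\label{key}
\end{equation}

We apply this identity twice. First let $\omega$ be a ground state of the chain $R$.
Since $\varphi_l$ vanishes near $k=0$ for $l\ge1$, Lemma~\ref{l2} gives
$\cD\lesssim\Delta$, and then $h\cE\lesssim\Delta$. The bracket in Eq.~(\ref{key})
is at most $W_Q(pm,\hat h)$, which proves the upper bound in Eq.~(\ref{cmp}).

Next let $\tw$ be the product of a ground state of the chain $Q$ on $p\mathbb Z$,
in the field $\hat h$, with the state $X=1$ on the other sites. Put
$\omega=\tw\circ\alpha^{-1}$. Then $N_{00}=\hat\nu$ and $N_{ll}=0$ for $l\ge1$, so
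Lemma~\ref{l2} again gives $\cD\lesssim\Delta$. The left side of Eq.~(\ref{key}) is
at most $W_R(m,h)$, which proves the lower bound.

Finally, Eq.~(\ref{var}) shows that for either chain $\partial_hW(m,0^+)$ is the
largest value of $|\bar Z|$ among periodic states with $\cN=0$. It is attained by a
limit of ground states as $h\to0^+$. The two constructions above carry states with
$\cN=0$ to states with $\cN=0$, and $\cD=0$ for them. Eq.~(\ref{cmpM}) now follows
from Eq.~(\ref{Zcmp}).
\end{proof}

\subsection{Renormalization of the field}

We do not need to compute $\kappa_p$ from its definition, because it is fixed by the
spontaneous magnetization. By Lemma~\ref{l1}, $M_R=\partial_hF(t,0^+)$. For $m<0$
we thus have \cite{OY,BGJS}
\begin{equation}
M_R=(1-\sinh^{-4}2\beta)^{1/8}
=(2\sqrt2\,|m|)^{1/8}\Big[1+\frac m{4\sqrt2}+O(m^2)\Big].
\label{Yang}
\end{equation}
Here we used $\log\sinh2\beta=-m/\sqrt2+O(m^3)$. Note that $m/(4\sqrt2)=cu_t$.

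Since $M_Q\le1$, Eqs.~(\ref{cmpM}) and (\ref{Yang}) imply $\kappa_p(0)\ne0$. We
divide Eq.~(\ref{cmpM}) by the same equation for block size $1$ and mass $pm$. For
$m\to0^-$ this gives
\begin{equation}
\Big|\frac{\kappa_p(m)}{\kappa_1(pm)}\Big|
=p^{-1/8}\,\frac{1+cu_t}{1+pcu_t}+o(m).
\label{kap}
\end{equation}
Both explicit terms are analytic at $m=0$. Hence Eq.~(\ref{kap}) holds for
\emph{both} signs of $m$, with remainder $O(m^2)$.

Let $\Psi(u_t,u_h)=F(t,h)-F(t,0)$. The function $W_Q$ is even in the field. Using
Eq.~(\ref{cmp}) for block sizes $p$ and $1$, we obtain
\[
W_R(m,h)=p^{-2}W_R(pm,h_1)+O(\Delta),\qquad
h_1=p^2h\,|\kappa_p(m)/\kappa_1(pm)| .
\]
By Eq.~(\ref{kap}), the scaling field of the point $(pm,h_1)$ is
$p^{15/8}u_h+O(hm^2)$. The remainder changes the free energy by
$O(hm^2)=O(\Delta)$, since $|M|\le1$. With Lemma~\ref{l1} we arrive at
\begin{equation}
\Psi(u,v)=p^{-2}\,\Psi(pu,p^{15/8}v)+O(\Delta),\qquad p=2,3 .
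\label{RG}
\end{equation}

\section{The critical equation of state}
\label{s4}

\subsection{The scaling function}

\begin{proof}[Proof of Theorem~\ref{t1}]
Put $\Psi_j(u,v)=4^j\Psi(2^{-j}u,2^{-15j/8}v)$ and $L_j=j+|\log r|$.
Eq.~(\ref{RG}) with $p=2$ gives
\begin{equation}
|\Psi_{j+1}-\Psi_j|\lesssim2^{-7j/4}\,r^{15/4}L_j .
\label{tel}
\end{equation}
Thus $\Psi_j$ converges, uniformly on compact subsets of
$\mathbb R\times[0,\infty)$, to a continuous function $G$. Summing
Eq.~(\ref{tel}) gives Eq.~(\ref{main}).

By construction $G$ is homogeneous for $\lambda=2$. We next apply Eq.~(\ref{RG})
with $p=3$ at the point $(2^{-j}u,2^{-15j/8}v)$, multiply by $4^j$, and let
$j\to\infty$. This gives homogeneity for $\lambda=3$. The numbers $2^i3^j$ with
$i,j\in\mathbb Z$ are dense in $(0,\infty)$, so homogeneity holds for all $\lambda$
by continuity.
\end{proof}

\subsection{Derivatives with respect to the field}

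In App.~\ref{aB} we show that for every $N\ge1$ there is a constant $d_N$ such that
\begin{equation}
|\partial_h^NF(t,h)|\lesssim r^{2-15N/8}|\log r|^{d_N}.
\label{apri}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t2}]
On an interval of length $\ell$ the Landau--Kolmogorov inequality reads, in the
supremum norm,
\[
\|f^{(n)}\|\lesssim\ell^{-n}\|f\|+\|f\|^{1-n/N}\|f^{(N)}\|^{n/N}\qquad(n<N).
\]
We apply it to $f=\Psi_{j+1}-\Psi_j$, at fixed $u$, on the interval
$[v,v+r^{15/8}]$. Along this interval $r$ changes by a bounded factor.
Eq.~(\ref{tel}) bounds $\|f\|$, and Eq.~(\ref{apri}) gives
$\|f^{(N)}\|\lesssim r^{2-15N/8}L_j^{d_N}$. Hence, for some constant $d$,
\[
|\partial_v^n(\Psi_{j+1}-\Psi_j)|\lesssim
r^{2-15n/8}\,(2^{-j}r)^{\frac74(1-n/N)}L_j^{d}.
\]
This is summable in $j$. Therefore $G$ is $n$ times continuously differentiable in
$v$, and Eq.~(\ref{der}) follows by taking $N$ large.
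\end{proof}

\subsection{Amplitudes and couplings}

\begin{proof}[Proof of the Corollary]
Part (b) follows from Eq.~(\ref{der}) at $h=0$, from homogeneity and from
Eq.~(\ref{fields}). The linear term has coefficient $c\,[n+2-15n/8]$.

We next collect some properties of $\cM$. It is homogeneous of degree $1/8$. It is
nondecreasing in $v$, and it is concave in $v$ by the GHS inequality \cite{GHS}. For
$v>0$ it is jointly continuous, because $G$ is continuous, and convex and
differentiable in $v$. The bound $M(0,h)\gtrsim h^{1/15}$ \cite{CGN14} gives
$\cM(0,1)>0$. Thus, for each $u$,
\begin{equation}
\cM(u,v)\sim\cM(0,1)\,v^{1/15}\qquad(v\to\infty).
\label{large}
\end{equation}
A concave nondecreasing function that is unbounded has a positive derivative.
Therefore $\partial_v\cM>0$, and in particular $C_2^+>0$.

For part (a), note that $\cM(-1,0)>0$ by Eq.~(\ref{Yang}). Hence
$\cM\asymp r^{1/8}$ outside the sector $u>0$, $v\le u^{15/8}$. There the claim is
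Eq.~(\ref{der}) with $n=1$. Inside the sector $\cM\asymp v\,r^{-7/4}$. We integrate
Eq.~(\ref{der}) with $n=2$ from $h=0$, which gives an error $O(hr^{-\eta})$ in $M$.
This proves Eq.~(\ref{eos}).

For part (c) we need $C_4^+<0$. By the Lee--Yang theorem \cite{LY}, the
magnetization in a finite volume with free boundary conditions is a positive
multiple of $\sum_j2h/(h^2+y_j^2)$, with real $y_j$. It follows that
$M\ge\chi_2h+\chi_4h^3/6$ for $t>0$. In the limit,
$\cM(1,v)\ge C_2^+v+C_4^+v^3/6$. Since $C_2^+>0$, this is compatible with
Eq.~(\ref{large}) only if $C_4^+<0$.

Now regard $\mu_t=u_t^{-1/8}M/(1+cu_t)$ as a function of $v=u_hu_t^{-15/8}$. By
Theorem~\ref{t2}, $\mu_t=\cM(1,\cdot)+O(t^{7/4-\eta})$ on bounded intervals,
together with each derivative. The normalizations cancel in Eq.~(\ref{Bt}), which
becomes
\[
z=\big[-\mu_t'''(0)/\mu_t'(0)^3\big]^{1/2}\mu_t(v),\qquad
{\cal B}_t=\big[-\mu_t'''(0)/\mu_t'(0)\big]^{1/2}\,v .
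\]
The limit $\cM(1,\cdot)$ is a diffeomorphism of $[0,\infty)$. Part (c) therefore
follows from the inverse function theorem.
\end{proof}

\section{Conclusions}
\label{s5}

We have proved that the square-lattice Ising model obeys a scaling equation of state
throughout the critical region, and that the first correction to it is entirely due
to the nonlinearity of the scaling fields. What remains is of relative order
$r^{7/4-\eta}$. In particular, no correction linear in $t$ affects the function
${\cal B}(z)$ or any of the couplings $r_{2n}$. The argument has two main
ingredients:
\begin{description}
\item{1]} The field excites few fermions of large momentum. The discretization of
the free Hamiltonian therefore changes the energy only by $O(\Delta)$.
\item{2]} In such states every localized modification of the spin operator acts as a
multiple of the spin. The multiple is smooth across the critical point, so it can be
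read off in the ordered phase.
\end{description}
The same estimates show that the quantum Ising chain has the same scaling function.
Indeed, Eq.~(\ref{cmp}) with $p=1$ gives
$W_Q(m,h)=G(u_t,u_h/|\kappa_1(m)|)+O(\Delta)$.

We have not computed the constants in the error terms, so our bounds do not certify
the digits of the numerical estimates. We have also not treated the coupling $g_4$,
which involves the correlation length, or the analyticity of $G$ in the temperature.
The fits of Ref.~\cite{CHPV} use further terms of the scaling fields, which lie
beyond the order reached here. Proving those would require expanding the effect of
the fast fermions in powers of $h$, instead of bounding it.

\appendix

\section{Expansion of localized operators}
\label{aA}

In this appendix we prove Lemma~\ref{l3}. We put $\mu=\tanh(pm/2)$, and we write
$\zeta=e^{iK}$ for the Fourier variable of the coarse chain.

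\subsection{Linear relations}

Let $q=(1+\zeta)/(1-\zeta)=i\cot(K/2)$. Then
\[
\tilde U=U_0\,\frac{1+\mu q}{|1+\mu q|},\qquad
U_0=\frac{(1-\zeta)^{1/2}}{(1-\zeta^{-1})^{1/2}} .
\]
We define $w_\pm(\zeta)=(1-\zeta)^{3/2}(1\mp\mu q/2)$. These are power series in
$\zeta$ whose coefficients are real, bounded and affine in $\mu$. On the unit circle
$|w_\pm|^2\lesssim(m^2+K^2)^{3/2}$.

The difference $\tilde U(1-\mu q/2)-U_0(1+\mu q/2)$ is $O(\mu^2/K^2)$ for
$|K|\ge|\mu|$, and $O(|\mu/K|)$ for $|K|\le|\mu|$. After multiplication by
$|K|^{3/2}$, its $L^2$ norm is $O(m^2|\log|m||^{1/2})$. We also have
$q(1/\zeta)=-q(\zeta)$ and $1-\zeta=-\zeta(1-\zeta^{-1})$. Hence, up to an error of
that size in $L^2$,
\begin{equation}
\tilde U\,w_+(\zeta)\simeq\zeta^2w_+(\zeta^{-1}),\qquad
\tilde U\,w_-(\zeta^{-1})\simeq-\zeta^{-1}w_-(\zeta).
\label{WH}
\end{equation}
For $j\in\mathbb Z$ put
\begin{align*}
D_j&=\tB\big(\zeta^jw_+(\zeta)\big)-i\tA\big(\zeta^{j+2}w_+(\zeta^{-1})\big),\\
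D'_j&=\tB\big(\zeta^jw_-(\zeta^{-1})\big)+i\tA\big(\zeta^{j-1}w_-(\zeta)\big).
\end{align*}
By Eq.~(\ref{WH}), these operators are within $O(\cE)$ in norm of
$2\tilde a_0(\zeta^jw_+(\zeta))$ and $2\tilde a_0(\zeta^jw_-(\zeta^{-1}))$,
respectively. By the definition of $\cD$, each of them therefore satisfies
\begin{equation}
\tw(D^\dagger D)\lesssim\cE^2,
\label{small}
\end{equation}
uniformly in $j$. The same holds for $D=B_x-iA_x$ with $x\notin p\mathbb Z$.

We call an operator \emph{null} if it has the form $\Lambda=D+ZD'^\dagger Z$, where
$D$ and $D'$ are multiples of the operators just listed. Let $\Pi$ be a product of
Majorana operators $\psi_i$. In $\tw(Z\Pi\Lambda)$, the term containing $D$ is
$O(\cE)$ by the Schwarz inequality. In the other term we anticommute
$ZD'^\dagger Z$ to the left through $\Pi$. This leaves
$\pm\tw(D'^\dagger Z\Pi)=O(\cE)$ and a sum of contractions:
\begin{equation}
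\tw(Z\Pi\Lambda)=\sum_i\pm\{\psi_i,ZD'^\dagger Z\}\,\tw(Z\Pi_i)+O(\cE).
\label{contr}
\end{equation}
Here $\Pi_i$ is $\Pi$ with $\psi_i$ omitted. The anticommutators are bounded numbers,
affine in $\mu$.

The operators $A_x$ and $B_x$ with $x\notin p\mathbb Z$ are null. So are
\begin{align*}
\Lambda_j&=\tfrac12(D_j+ZD_j^\dagger Z)
=\tB\big(P_{<0}\,\zeta^jw_+(\zeta)\big)
-i\tA\big(P_{\ge1}\,\zeta^{j+2}w_+(\zeta^{-1})\big),\\
\Lambda'_j&=\tfrac12(D'_j-ZD_j'^\dagger Z)
=\tB\big(P_{\ge0}\,\zeta^jw_-(\zeta^{-1})\big)
+i\tA\big(P_{\le0}\,\zeta^{j-1}w_-(\zeta)\big),
\end{align*}
where $P$ keeps the indicated powers of $\zeta$. These are \emph{finite} sums of
Majorana operators. At $\mu=0$, with $(1-\zeta)^{3/2}=\sum_ns_n\zeta^n$, they read
\begin{align*}
\Lambda_j&=-i(\tA_{j+2}+s_1\tA_{j+1}+\dots+s_{j+1}\tA_1),&&j\ge0,\\
\Lambda_{-1}&=\tB_{-1}-i\tA_1,\\
\Lambda_j&=\tB_j+s_1\tB_{j+1}+\dots+s_{-j-1}\tB_{-1},&&j\le-2,\\
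\Lambda'_j&=\tB_j+s_1\tB_{j-1}+\dots+s_j\tB_0+i\delta_{j1}\tA_0,&&j\ge1,\\
\Lambda'_j&=i(\tA_{j-1}+s_1\tA_j+\dots+s_{1-j}\tA_0)+\delta_{j0}\tB_0,&&j\le0.
\end{align*}
This system is triangular. Every $\tA_y$ and $\tB_y$, other than the three
\emph{basic} operators $\tA_0,\tB_0,\tA_1$, is the first term of exactly one line.
The system is solved by the coefficients of $(1-\zeta)^{-3/2}$, which grow
polynomially.

For $\mu\ne0$ we insert the exact $\Lambda_j$, $\Lambda_j'$ into this solution. The
remainder is $\mu$ times a finite sum of Majorana operators, to which we apply the
same solution once more. Thus any Majorana operator $\psi$ at site $x$ can be written
as
\begin{equation}
\psi=(\text{basic operators})+(\text{null operators})
+\mu^2(\text{Majorana operators}).
\label{dec}
\end{equation}
Each bracket is a finite linear combination with coefficients affine in $\mu$. Their
absolute values sum to $O((2+|x|)^{a_0})$ for a fixed $a_0$.

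\subsection{Reduction of a product}

Consider an even product $\Pi=\Pi^0\psi_1\cdots\psi_n$. Here $\Pi^0$ is a product of
basic operators, and the $\psi_i$ are distinct and not basic. We insert
Eq.~(\ref{dec}) for $\psi_n$. The basic terms anticommute with
$\psi_1,\dots,\psi_{n-1}$ and are absorbed into $\Pi^0$. Each null term gives, by
Eq.~(\ref{contr}), at most $n+2$ shorter products and an error $O(\cE)$. The last
term is an error, because $\mu^2\lesssim\cE$.

After at most $n$ such steps only the four even products of basic operators remain.
Their coefficients are polynomials in $\mu$ that do not depend on the state. The sum
of the absolute values of the coefficients of these polynomials, and the total error
divided by $\cE$, are both bounded by
\[
C^n\,n!\prod_{i}(2+|x_i|)^{a_0}.
\]
Each site carries only two Majorana operators, so $n!\le4^n\prod_i(2+|x_i|)$. The
bound is therefore at most $\|\Pi\|_a$ for a suitable $a$. We drop the powers
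$\mu^2$ and higher and replace $\mu$ by $pm/2$, which adds an error of the same form.

It remains to treat the three basic bilinears. The operator $Z\tA_0\tB_0=iZ_0X_0$ is
Hermitian and changes sign under complex conjugation, so
\[
\tw(Z\tA_0\tB_0)=0 .
\]
Periodicity gives $\tw(Z_{\pm p})=\tw(Z)$. With Eq.~(\ref{ZZ}) this yields
\[
\tw(Z\,i\tA_1\tB_0)=\tw(Z)+O(\cE),\qquad
\tw(Z\,i\tA_0\tB_{-1})=\tw(Z)+O(\cE).
\]
Finally, we apply Eq.~(\ref{contr}) with $\Pi=\tA_0$ and
$\Lambda_{-1}=(1-\mu/2)(\tB_{-1}-i\tA_1)$. Combined with the last relation, it gives
\[
\tw(Z\tA_0\tA_1)=(\tfrac12+\mu)\,\tw(Z)+O(\cE).
\]
This proves Lemma~\ref{l3} for products. The general case follows by linearity.
\qed

\section{Bounds on the derivatives of the free energy}
\label{aB}

In this appendix we prove Eq.~(\ref{apri}). Theorem~\ref{t1} gives $\Psi=O(r^2)$.
Since $F$ is convex in $h$, we obtain
\begin{equation}
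M(t,h)\le r^{-15/8}\big[F(t,h+r^{15/8})-F(t,h)\big]\lesssim r^{1/8}.
\label{Mb}
\end{equation}

Suppose first that $h\ge|m|^{15/8}$. By the Lee--Yang theorem \cite{LY}, $M$ is
analytic with nonnegative real part for ${\rm Re}\,h>0$. Carath\'eodory's inequality
in the disc of centre $h$ and radius $h$ gives $|\partial_h^nM|\le2\,n!\,M/h^n$.
Together with Eq.~(\ref{Mb}), this proves Eq.~(\ref{apri}).

Now let $0\le h\le|m|^{15/8}$. At $h=0^+$ the connected two-point function decays
along an axis at the rate $m$ for $t>0$ and $2|m|$ for $t<0$ \cite{MW}. By
reflection positivity it is, along the axis, the moment sequence of a positive
measure of mass at most one. Its values off the axis are bounded by those on the
axis. The GHS inequality \cite{GHS} extends the resulting bound to $h\ge0$:
\[
0\le\langle\sigma_0;\sigma_x\rangle\le e^{-|m|\,\|x\|_\infty}.
\]
The FKG inequality bounds the covariance of two products of spins by the sum of the
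two-point covariances between their sites \cite{Leb}. A set of $N$ points of diameter
$D$ splits into two groups at distance at least $D/N$. Its connected correlation
function $\langle\sigma_{x_1};\dots;\sigma_{x_N}\rangle$ is therefore
$O(e^{-|m|D/N})$. As in Ref.~\cite{Leb}, it follows that
\[
\partial_h^NF=\sum_{x_2,\dots,x_N}
\langle\sigma_0;\sigma_{x_2};\dots;\sigma_{x_N}\rangle .
\]
Let $\ell$ be a large multiple of $|\log|m||/|m|$. The sets of diameter $D>\ell$
then contribute $O(1)$.

To treat the other sets, let $S$ be the total spin in a square of side $3\ell$, and
put $\lambda=|m|^{15/8}/\log^2|m|$. Griffiths' inequalities and Eq.~(\ref{Mb}) give
\[
\log\langle e^{\lambda S}\rangle\lesssim\lambda\,\ell^2M(t,h+\lambda)\lesssim1 .
\]
All moments of the spins are nonnegative, so
$\langle S^k\rangle\lesssim k!\,\lambda^{-k}$. We expand the connected function in
moments. The sum of its absolute value over all $N$-tuples in the square is then
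$O(\lambda^{-N})$. By translation invariance, the sets with $D\le\ell$ contribute
$O(\ell^{-2}\lambda^{-N})$ to $\partial_h^NF$. Since $r\asymp|m|$ in this region,
Eq.~(\ref{apri}) follows. \qed

\end{document}
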